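\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\dv}{div}
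\DeclareMathOperator{\im}{im}

\title{Integral points of every large degree and bounded root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass{11G35 (primary), 11R29, 14G40 (secondary)}
\keywords{Skolem problem, local-global principle, root discriminant, arithmetic surface, covering radius}

\begin{abstract}
The theorem of Rumely and Moret-Bailly produces integral points, with prescribed $p$-adic behaviour, over some number field. We show that this field can be given any sufficiently large admissible degree $n$, Galois group $S_n$, and discriminant at most $C^n$, which is the smallest possible order of growth. For example, the unit equation has solutions in fields of bounded root discriminant of every large prime degree. The main tool is a bound for the covering radius of a lattice of sections which is uniform in an \'etale tower of arithmetic surfaces.
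\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
We are concerned with how ramified a number field must be if it has a given degree and carries a solution of a given Diophantine problem. We first fix the class of problems, and then state the theorem.

\begin{definition}
A \emph{Skolem problem} is a triple $(\cV,\Sigma,(\Omega_p)_{p\in\Sigma})$. Here $\cV$ is a quasi-projective $\Z$-scheme whose generic fiber $V$ is smooth, geometrically connected and of positive dimension, $\Sigma$ is a finite (possibly empty) set of primes, and $\Omega_p\subset V(\Q_p)$ is open and nonempty. A \emph{solution} is a closed point $x$ of $V$, with residue field $K$, such that
\begin{enumerate}
\item $x$ extends to an $\cO_K[1/\Sigma]$-point of $\cV$;
\item each $p\in\Sigma$ splits completely in $K$, and every embedding $K\to\Q_p$ sends $x$ into $\Omega_p$.
\end{enumerate}
If solutions exist, the \emph{index} $\delta$ is the greatest common divisor of their degrees.
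\end{definition}

By the theorem of Rumely \cite{rumely} and Moret-Bailly \cite[Th\'eor\`eme 1.3]{mb}, a solution exists whenever $\cV$ has a point over $\overline{\Z}_p$ for every $p\notin\Sigma$. That theorem says nothing about the discriminant of $K$. By Minkowski's bound a field of degree $n\geq2$ has $|\disc K|\geq c^n$ with $c>1$, and one can ask whether exponential growth is attained by the solutions of every Skolem problem, in all large degrees that the index allows. It is.

\begin{theorem}\label{main}
Consider a Skolem problem which has a solution, let $\delta$ be its index, and let $\varphi$ be a nonconstant rational function on $V$. There are constants $C$ and $n_0$ such that, for every multiple $n\geq n_0$ of $\delta$, there is a solution $x$ whose residue field $K$ has the following properties:
\begin{enumerate}
\item $[K:\Q]=n$, and the normal closure of $K$ has Galois group $S_n$;
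\item $|\disc K|\leq C^n$;
\item $\varphi$ is defined at $x$, and $\varphi(x)$ is a generator of $K$ of Weil height at most $C$.
\end{enumerate}
\end{theorem}

Quantitative forms of Rumely's theorem on arithmetic surfaces were obtained by Autissier \cite{autissier}, and irreducible divisors of small sections were studied by Charles \cite{charles}. These works use powers of a line bundle on a fixed scheme. Two features of Theorem \ref{main} go beyond them.
\begin{itemize}
\item The discriminant is exponential in $n$. Estimating the discriminant of a small section of the $n$th power of a fixed line bundle gives a bound of the shape $n^{O(n)}$.
\item The bound holds in every large admissible degree, including prime degrees when $\delta=1$, and for fields with no intermediate subfields.
\end{itemize}
Section \ref{sec:apps} applies the theorem to ranks of elliptic curves, to the unit equation, and to elliptic curves with everywhere good reduction.

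As in \cite{mb}, one place must be left free. For us this is always the infinite place, so we do not control the signature of $K$. We do not compute $C$.

The proof depends on the \'etale towers of arithmetic surfaces found by Keller and Pagano \cite{kp} (and independently by Chenal \cite{chenal}), on Bost's lower bound for the Faltings height, and on the reverse Minkowski theory of Regev and Stephens-Davidowitz \cite{rsd} together with the slicing theorem of Klartag and Lehec \cite{kl}. The construction of solutions as zeros of a section rigidified along the boundary is Moret-Bailly's.

\subsection{The role of the degree}
It is easy to put infinitely many algebraic points of bounded root discriminant on a curve. Take elements of bounded height in the layers of an infinite class field tower, and lift them along a fixed map to $\mathbb{P}^1$. The resulting fields contain large subfields of the tower, so this never produces a large prime degree. The same obstacle appears in the problem of minimal discriminants in prime degree \cite{odlyzko}, which is the case $\cV=\mathbb{A}^1$. Our subject is the general case, where the field must also carry a point of a prescribed scheme. We replace the tower of fields by a tower of geometrically connected curves, on which divisors of any degree can move.

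\subsection{The strategy}
The argument has four stages.
\begin{enumerate}
\item We map to $\cV$ an open part of an arithmetic surface $\cZ$ which has Galois \'etale covers $\cY\to\cZ$ of every degree $N=2^k$. Given $n$, we choose $N$ comparable to $n$, and a divisor $D$ of degree $n$ on $\cY_\Q$ made up of solutions. Suitable perturbations $1+g$ of the canonical section of $\cO(D)$ again vanish only at solutions.
\item We show that the lattice of allowed $g$ has covering radius $O(\sqrt N)$ in the $L^2$ norm. Every congruence class therefore contains a section of bounded mean square. This is the heart of the proof.
\item We prescribe $1+g$ modulo two primes so that its zero divisor is a single point with Galois group $S_n$.
\item We bound the discriminant of this point using the derivative of $1+g$.
\end{enumerate}
Stage (1) is carried out in Section \ref{sec:geom}, and stage (2) in Section \ref{sec:lattices}. Section \ref{sec:field} contains the lemmas for (3) and (4), and Section \ref{sec:final} proves the theorem.

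\section{Geometry}\label{sec:geom}

\subsection{A tower over a curve}
We fix the data of Theorem \ref{main}. A bar over a divisor on a generic fiber denotes its closure in the given model.

\begin{theorem}[{Keller--Pagano \cite[Theorem 1.1]{kp}}]
There are a regular projective arithmetic surface $\cS$ over $\Z$, a section $P$, and finite \'etale Galois covers $\cS_k\to\cS$ of degree $2^k$, for all $k\geq0$, such that each $\cS_k$ has geometrically connected generic fiber and $P$ splits completely in $\cS_k$.
\end{theorem}

\begin{proposition}\label{tower}
There are a smooth projective geometrically connected curve $Z/\Q$ with a regular projective model $\cZ$, an effective Cartier divisor $\cH$ on $\cZ$, a morphism $j:\cZ\setminus\cH\to\cV$ with $\varphi\circ j$ nonconstant, and open sets $\Omega'_p\subset j^{-1}(\Omega_p)$, such that the following hold.
\begin{enumerate}
\item The Skolem problem $(\cZ\setminus\cH,\Sigma,(\Omega_p'))$ has index $\delta$. It has distinct solutions $z_1,\dots,z_m$ whose degrees $e_1,\dots,e_m$ have greatest common divisor $\delta$.
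\item For every $N=2^k$ there is a finite \'etale Galois cover $\pi:\cY\to\cZ$ of degree $N$, with geometrically connected generic fiber $Y$, which is trivial over each $\bar z_i$.
\item Every point of $\Omega'_p$ is the center of a closed rigid analytic disc over which all these covers are trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose distinct solutions $x_1,\dots,x_m$ whose degrees have greatest common divisor $\delta$. By Bertini's theorem with prescribed points \cite{ak}, there is a smooth geometrically connected curve in $V$ through the $x_i$ on which $\varphi$ is nonconstant. (Make it pass also through two points where $\varphi$ has non-conjugate values.) Let $X$ be its smooth compactification. Choose a smooth ample curve $Z\subset X\times\cS_\Q$ through the points $z_i=(x_i,P)$. It dominates both factors. Its preimage in $X\times(\cS_k)_\Q$ is ample, hence geometrically connected.

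Embed $\cV$ in a projective $\Z$-scheme $\overline{\cV}$ as the complement of an effective Cartier divisor. Choose a regular projective model $\cZ$ to which the maps $Z\to\cS$ and $Z\to\overline{\cV}$ extend, and let $\cH$ be the pullback of the boundary. Put $\cY=\cZ\times_\cS\cS_k$. Since $\bar z_i$ maps into $P$, we get (2).

Let $\Omega'_p$ consist of the points of $j^{-1}(\Omega_p)$ whose image in $\cS(\Z_p)$ is congruent to $P$ modulo $p$. The covers $\cS_k$ are trivial over the residue disc of $P$, which gives (3). The $z_i$ are solutions of the new problem, and $j$ takes solutions to solutions, which gives (1).
\end{proof}

Until the end of Section \ref{sec:final}, a solution on $Z$ means a solution of this new problem. We write $\Gamma$ for the Galois group of $\pi$, $g_Z$ for the genus of $Z$, $H=\cH_\Q$, and $F=z_1+\dots+z_m$. We allow $N=1$.

\subsection{Perturbing divisors}
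We write $1$ for the canonical section of $\cO(D)$.

\begin{lemma}\label{perturb}
Let $E$ be a reduced divisor on $Z$ which is a sum of solutions. There is an integer $M\geq1$, independent of $N$, with the following property. Suppose that $0\leq D\leq\pi^*E$ and
$$g\in M\cdot H^0(\cY,\cO(\bar D-\pi^*\cH)),\qquad 1+g\neq0.$$
Then $\pi$ maps every zero on $Y$ of the section $1+g$ of $\cO(D)$ to a solution.
\end{lemma}

\begin{proof}
Away from $\Sigma$, the divisor $\bar D$ misses $\pi^*\cH$. So $1+g$ does not vanish on $\pi^*\cH$ there, which gives integrality.

Let $p\in\Sigma$. Around the points of $E(\Q_p)$ choose disjoint discs $\{|t|\leq1\}$, centered at $t=0$, over which the covers are trivial and whose $\Q_p$-points lie in $\Omega'_p$. If $s\in H^0(\cY,\pi^*\cO(\bar E))$, then on each sheet over such a disc $ts$ is a power series in $\Q_p\langle t\rangle$. Its norm is bounded by a constant depending only on the model $\cO(\bar E)$ and the disc. So if $M$ is sufficiently divisible by $p$, then $t(1+g)=t+h$ with $\|h\|<1$. This has exactly one zero in the disc, which is $\Q_p$-rational. The sheets centered at points of $D$ thus account for all $\deg D$ zeros.
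\end{proof}

\begin{lemma}\label{reference}
For arbitrarily large $d_0$ there are reduced divisors $D_0,D_1,\dots$ on $Z$, disjoint from $F$, such that $D_t$ is a sum of solutions and has degree $d_0+te_1$.
\end{lemma}

\begin{proof}
There are infinitely many solutions on $Z$: apply the theorem of Rumely and Moret-Bailly to $\cZ\setminus\cH$ with the closures of finitely many points removed. This gives $D_0$, which we take of degree at least $2g_Z+\deg H$.

Given $D_t$, apply Lemma \ref{perturb} with $N=1$ and $D=E=D_t+z_1$. By Riemann--Roch we may choose $g$ as in that lemma with a pole at $z_1$. For all but finitely many integers $a$, the zero divisor of $1+ag$ is reduced and disjoint from $F$. Take one of these as $D_{t+1}$.
\end{proof}

\section{Lattices of sections}\label{sec:lattices}

From now on $C$ and $c$ denote positive constants, which may change from line to line. They may depend on objects fixed on $\cZ$, but never on $N$. In proving an estimate we may therefore discard finitely many values of $N$.

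\subsection{Euclidean lattices}
For a Euclidean lattice $\Lambda\neq0$, put $\nu(\Lambda)=\covol(\Lambda)^{1/\rk\Lambda}$. Write $R(\Lambda)$ for its covering radius. The lattice is \emph{semistable} if every nonzero sublattice $\Lambda'$ has $\nu(\Lambda')\geq\nu(\Lambda)$.

Every lattice has a canonical filtration by primitive sublattices, whose graded pieces are semistable with strictly increasing $\nu$ \cite{grayson}. The filtration is preserved by isometries. Write $\nu_{\max}(\Lambda)$ for the value of $\nu$ on the last graded piece. Every nonzero quotient lattice of $\Lambda$ has $\nu\leq\nu_{\max}(\Lambda)$.

\begin{theorem}[{\cite[\S6]{rsd}, \cite{kl}}]\label{slicing}
There is an absolute constant $C_0$ such that
$$R(\Lambda)\leq C_0\sqrt{\rk\Lambda}\;\nu_{\max}(\Lambda).$$
\end{theorem}

Indeed, \cite{rsd} shows that a semistable lattice of rank $r$ and covolume $1$ has covering radius $O(L_r\sqrt r)$, where $L_r$ is the largest isotropic constant of a symmetric convex body in $\R^r$. By \cite{kl}, $L_r$ is bounded. Finally, $R^2$ is subadditive along a filtration.

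\subsection{First estimates}
Fix a projective embedding of $\cZ$. Let $\cA$ be $\cO(1)$ with the Fubini--Study metric, and $\mu$ its curvature form. We pull all metrics and measures back to $Y(\C)$. For a hermitian line bundle $\cL$ on $\cZ$, with generic fiber $L$, put
$$\Lambda(\cL)=H^0(\cY,\pi^*\cL),\qquad \|s\|^2=\int_{Y(\C)}|s|^2\,\mu .$$
This is a Euclidean lattice of rank at most $CN$, on which $\Gamma$ acts by isometries. Let $h$ be the height of $1$-cycles on $\cY$ with respect to $\pi^*\cA$. It is nonnegative on effective cycles.

\begin{lemma}\label{short}
Every nonzero $s\in\Lambda(\cL)$ satisfies
$$0\leq h(\dv s)\leq CN+\tfrac12N\deg(\cA_\Q)\log(\|s\|^2/N).$$
Hence $\|s\|\geq c\sqrt N$, and every nonzero sublattice of $\Lambda(\cL)$ has $\nu\geq c$.
\end{lemma}

\begin{proof}
We have $h(\dv s)=N(\cA\cdot\cL)+\int\log|s|\,\mu$, where $\cA\cdot\cL$ is the arithmetic intersection number on $\cZ$. Apply Jensen's inequality. The last assertion follows because, by Minkowski's theorem, a lattice of rank $r$ has a nonzero vector of length at most $\sqrt r\,\nu$.
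\end{proof}

\begin{lemma}\label{covol}
If $\deg L$ is sufficiently large in terms of $Z$, then $\covol\Lambda(\cL)\leq C^N$.
\end{lemma}

\begin{proof}
Choose a section of $(L\otimes\omega_Z^{-1})^{2}$ with nonzero reduced divisor, and let $q:Z'\to Z$ be the associated double cover. Then $\omega_{Z'}\cong q^*L$. Choose a regular projective model $\cZ'$ mapping to $\cZ$, and put $\cY'=\cZ'\times_\cZ\cY$. This is regular. Its generic fiber $Y'$ is a ramified double cover of $Y$, so is geometrically connected, and it has genus $g'\leq CN$.

Give $\Lambda'=H^0(\cY',\omega_{\cY'/\Z})$ the norm $(\frac i2\int\eta\wedge\bar\eta)^{1/2}$. This lattice does not depend on the regular model. Let $k$ be a number field over which $Y'$ has semistable reduction. The trace map embeds the differentials of a regular model of $Y'_k$ into $\Lambda'\otimes\cO_k$. So $-\log\covol\Lambda'$ is at least the stable Faltings height of the Jacobian of $Y'$. By Bost's inequality (see the appendix of \cite{gr}), this height is at least $-C_1g'$ with $C_1$ absolute. Thus $\covol\Lambda'\leq C^N$.

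Let $\Lambda^\pm$ be the eigenlattices of the covering involution. They are orthogonal and their sum contains $2\Lambda'$. Lemma \ref{short}, applied to the covers $\cY'\to\cZ'$, gives $\covol\Lambda^+\geq c^N$. Hence $\covol\Lambda^-\leq C^N$.

Under $\omega_{Z'}\cong q^*L$, the space $\Lambda^-\otimes\Q$ is the pullback of $H^0(Y,\pi^*L)$. Fix an integer $b\geq1$ with $b\,\omega_{\cZ'/\Z}\subset q^*\cL$. For $\eta\in\Lambda^-$, the section of $\pi^*L$ corresponding to $b\eta$ is integral, because $\cY$ is normal and $\cY'\to\cY$ is surjective. Its norm is at most $C\|\eta\|$, as one sees by comparing metrics and measures on $Z'(\C)$. So we have a map of bounded operator norm from $\Lambda^-$ onto a finite index sublattice of $\Lambda(\cL)$, and the lemma follows.
\end{proof}

\subsection{Linear forms of small rank}
Lemma \ref{covol} bounds the average of $\log\nu$ over the canonical filtration. To bound its maximum we need some algebraic geometry.

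Let $X$ be a smooth projective connected curve of genus $g$ over an algebraically closed field, and let $M=M_1\otimes M_2$ be a line bundle on $X$. For an effective divisor $B$, let $\langle B\rangle\subset H^0(M)^*$ be the annihilator of $H^0(M(-B))$. The \emph{rank} of $\xi\in H^0(M)^*$ is the rank of the form $(a,w)\mapsto\xi(aw)$ on $H^0(M_1)\times H^0(M_2)$. The first lemma is a form of the determinantal description of secant varieties (compare \cite{ravi}).

\begin{lemma}\label{secant}
Suppose $\deg M_1\geq2g+\kappa$ and $\deg M_2>\deg M_1+2g-2$. If $\xi$ has rank at most $\kappa$, then $\xi\in\langle B\rangle$ for some $B$ of degree at most $\kappa$.
\end{lemma}

\begin{proof}
By Serre duality, $\xi$ is the class of an extension
$$0\to\omega_X\otimes M_2^{-1}\to\mathcal{E}\to M_1\to0,$$
and the connecting map $H^0(M_1)\to H^0(M_2)^*$ is the form above. Its kernel has dimension at least $h^0(M_1)-\kappa>g$, and lifts to $H^0(\mathcal{E})$. Since $\deg\mathcal{E}<0$, these lifts generate a subsheaf of rank one. It maps isomorphically onto some $M_1(-B)\subset M_1$. The extension therefore splits over $M_1(-B)$, which says that $\xi\in\langle B\rangle$. As $h^0(M_1(-B))>g$, this bundle is nonspecial, and Riemann--Roch gives $\deg B\leq\kappa$.
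\end{proof}

The second lemma is a submodularity argument, in the spirit of Shearer's inequality.

\begin{lemma}\label{spread}
Suppose that a group $\Gamma$ of order $N$ acts freely on $X$, that $M$ is $\Gamma$-equivariant, and that $\deg M>2g-2+2N$. Let $U_0\subset H^0(M)^*$ be a $\Gamma$-stable subspace. Let $U\subset U_0$ be a subspace each of whose elements lies in some $\langle B\rangle$ with $\deg B\leq N/2$. Then $\dim U\leq\frac12\dim U_0$.
\end{lemma}

\begin{proof}
Write $\vee$ and $\wedge$ for the maximum and minimum of divisors. If $\deg B\leq2N$ then $\dim\langle B\rangle=\deg B$. So for $B,B'$ of degree at most $N$,
$$\langle B\rangle+\langle B'\rangle=\langle B\vee B'\rangle,\qquad \langle B\rangle\cap\langle B'\rangle=\langle B\wedge B'\rangle .$$
In particular, for $\xi\in U$ there is a least divisor $B_\xi$ of degree at most $N$ with $\xi\in\langle B_\xi\rangle$.

Choose $\xi\in U$ with $\deg B_\xi$ maximal, and let $\xi'\in U$. Every $\eta$ in the span of $\xi$ and $\xi'$ has $B_\eta\leq B_\xi\vee B_{\xi'}$. There are finitely many such divisors, so this span lies in a single $\langle B_\eta\rangle$. Then $B_\xi\leq B_\eta$, and maximality forces equality. Thus $U\subset\langle B_\xi\rangle$.

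It now suffices to show that
$$\Phi(B)=\dim(U_0\cap\langle B\rangle)-\frac{\deg B}{N}\dim U_0$$
is never positive. Suppose that its maximum is positive. Every maximizer then has degree less than $N$. For two maximizers we have $\Phi(B\vee B')+\Phi(B\wedge B')\geq\Phi(B)+\Phi(B')$, so $B\wedge B'$ is a maximizer too. The least maximizer is therefore a nonzero $\Gamma$-invariant divisor of degree less than $N$. This is impossible, since the action is free.
\end{proof}

\subsection{The covering radius}

\begin{proposition}\label{covering}
If $\deg L$ is sufficiently large in terms of $Z$, then $\nu_{\max}(\Lambda(\cL))\leq C$. Consequently $R(\Lambda(\cL))\leq C\sqrt N$.
\end{proposition}

\begin{proof}
The second assertion follows from the first and Theorem \ref{slicing}. Write $\cL=\cL_1\otimes\cL_2$, where $\cL_1$ is a fixed power of $\cA$. We may suppose that Lemma \ref{covol} applies to all three bundles, that $\deg L_1\geq2g_Z$, and that $\deg L_2>\deg L_1+2g_Z-2$. We also suppose $N\geq2$.

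By Lemmas \ref{short} and \ref{covol}, there is a constant $C'$ such that, in each of the three lattices, the graded pieces with $\nu>C'$ have total rank at most $N/6$. So there are primitive sublattices $W_i\subset\Lambda(\cL_i)$ of corank at most $N/6$ with $\nu_{\max}(W_i)\leq C'$. Let $Q$ be the last graded piece of $\Lambda(\cL)$, and $r$ its rank. If $r>N/6$ then $\nu(Q)\leq C'$ and we are done, so assume $r\leq N/6$. For $a\in W_1$, let
$$T_a:W_2\to Q$$
be multiplication by $a$ followed by the projection. We shall find a short $a$ for which $T_a$ has large rank.

\emph{Step 1: the generic rank.} Fix a prime $p$ at which $\cZ$ is smooth. The curve $X=\cY_{\overline{\F}_p}$ is smooth and connected, of genus $N(g_Z-1)+1$, with a free action of $\Gamma$. Let a tilde denote tensor product with $\overline{\F}_p$. By the degree assumptions, our three lattices reduce to the full spaces of sections on $X$, and Lemmas \ref{secant} (with $\kappa=N/2$) and \ref{spread} apply.

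Choose $a\in\widetilde W_1$ for which the rank $\rho_0$ of $T_a$ is maximal. Then $T_b(\ker T_a)\subset\im T_a$ for every $b\in\widetilde W_1$, since otherwise a general member of the pencil spanned by $T_a$ and $T_b$ would have larger rank. Let $U\subset\widetilde Q^*$ be the annihilator of $\im T_a$. For $\xi\in U$, the form $\xi(bw)$ vanishes on $\widetilde W_1\times\ker T_a$. These two subspaces have codimension at most $N/6$ and $N/3$ in the spaces of sections. So $\xi$ has rank at most $N/2$. The subspace $\widetilde Q^*$ is $\Gamma$-stable, and the two lemmas give $r-\rho_0=\dim U\leq r/2$. Thus $\rho_0\geq r/2$.

\emph{Step 2: a short multiplier.} Some $\rho_0\times\rho_0$ minor of $T_a$ is a nonzero polynomial in $a$, of degree $\rho_0$. At a point where $T_a$ has rank $\rho$, it vanishes to order at least $\rho_0-\rho$. The average order of vanishing of a nonzero polynomial of degree $\rho_0$ at the $\F_p$-points of affine space is at most $\rho_0/p$ \cite[Lemma 8]{dkss}. So some class in $W_1/pW_1$ gives rank at least $\rho_0/2\geq r/4$. By Theorem \ref{slicing}, this class has a representative $a$ with
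$$\|a\|\leq pR(W_1)\leq C\sqrt N.$$
The rank $\rho$ of $T_a$ over $\Q$ is at least $r/4$.

\emph{Step 3: the norm of $T_a$.} Identify $Q\otimes\R$ with the orthogonal complement of the kernel of $\Lambda(\cL)\otimes\R\to Q\otimes\R$. Choose an orthonormal basis $u_1,\dots,u_r$, and put $\beta=\sum|u_i|^2$. This function on $Y(\C)$ is $\Gamma$-invariant and has integral $r$. Over a small disc in $Z(\C)$, its integral on each of the $N$ sheets is therefore at most $r/N$. The mean value inequality for the holomorphic sections $u_i$ now gives $\beta\leq Cr/N$ everywhere. Hence the Hilbert--Schmidt norm satisfies
$$\|T_a\|_{\mathrm{HS}}^2=\sum_i\|T_a^*u_i\|^2\leq\int|a|^2\beta\,\mu\leq Cr\leq4C\rho .$$
So the product of the $\rho$ nonzero singular values of $T_a$ is at most $C^\rho$. The quotient lattice $W_2/\ker T_a$ has $\nu\leq C'$. It follows that the sublattice $T_a(W_2)$ of $Q$ has $\nu\leq C$. Since $Q$ is semistable, $\nu(Q)\leq C$.
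\end{proof}

\subsection{Allowing extra poles}
The degrees of line bundles pulled back from $Z$ are multiples of $N$. We reach the other degrees by allowing poles on part of $\pi^*F$.

\begin{lemma}\label{vanishing}
Every line bundle $L$ on $Z$ of sufficiently large degree has an extension $\cL$ to $\cZ$ such that $H^1(\cY,\pi^*\cL)=0$ for all $N$.
\end{lemma}

\begin{proof}
We first show that $H^1(\cY_{\F_p},\pi^*\cA^e)=0$ for all $p$ and $N$, if $e$ is large. At smooth fibers it suffices that $\deg\cA_\Q^e>2g_Z-2$. At each of the finitely many other fibers, the structure sheaf of $\cZ_{\F_p}$ has a finite filtration whose graded pieces either have finite support or are direct images of line bundles $M$ on normalizations $E$ of irreducible components. Once $\deg(M\otimes\cA^e)>\deg\omega_E$, the bundle $M\otimes\cA^e$ has no $H^1$ on any \'etale cover of $E$. This proves the claim, and hence $H^1(\cY,\pi^*\cA^e)=0$.

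Adding an effective horizontal divisor preserves this vanishing, because such a divisor is affine. If $\deg L$ is large, then $L\cong\cA_\Q^e(G)$ with $G$ effective, and we take $\cL=\cA^e(\bar G)$.
\end{proof}

Fix such an $\cL$, and metrics on $\cL$ and $\cL(\bar F)$. For a divisor $0\leq B\leq\pi^*F$, put
$$\Lambda_B=H^0(\cY,(\pi^*\cL)(\bar B))\subset\Lambda(\cL(\bar F)).$$
Since $H^1$ still vanishes, $\Lambda_B$ surjects onto the sections of $(\pi^*\cL)(\bar B)$ on every fiber of $\cY$.

\begin{corollary}\label{poles}
If $\deg L$ is sufficiently large in terms of $Z$, then $R(\Lambda_B)\leq C\sqrt N$, with $C$ independent of $B$.
\end{corollary}

\begin{proof}
Let $y$ be a point of $B$ above $z_i$. Then $\bar y\cong\bar z_i$. As $H^1(\cY,\pi^*\cL)=0$, each element of the fixed lattice $H^0(\bar z_i,\cL(\bar z_i)|_{\bar z_i})$ is the polar part at $y$ of an element of $\Lambda_B$ with no other pole. So, given $s\in\Lambda_B\otimes\R$, we can subtract a lattice vector and assume that all the polar parts of $s$ are bounded by $C$.

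Using cutoff functions on fixed discs around $F(\C)$, choose a section $\sigma$, smooth away from $B$, which is meromorphic near $B$ with these polar parts and satisfies $\|\sigma\|,\|\bar\partial\sigma\|\leq C\sqrt N$. Here $\sigma$ is measured in $L(F)$ and $\bar\partial\sigma$ in $L$. The bundle $L\otimes\omega_Z^{-1}$ has a metric of positive curvature, and the lower bound on the curvature is preserved by pullback. H\"ormander's estimate therefore gives a smooth section $u$ of $\pi^*L$ with $\bar\partial u=\bar\partial\sigma$ and $\|u\|\leq C\sqrt N$.

Average $\sigma-u$ with its complex conjugate. We get $s'\in\Lambda_B\otimes\R$ with the same polar parts as $s$, and $\|s'\|\leq C\sqrt N$. Now $s-s'\in\Lambda(\cL)\otimes\R$, and Proposition \ref{covering} finishes the proof.
\end{proof}

\section{Controlling the residue field}\label{sec:field}

\subsection{Prime divisors in ray classes}

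\begin{lemma}\label{primes}
There is an absolute constant $d_*$ with the following property. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_\ell$, with $\ell\geq3$. Let $\fm$ be an effective divisor and put $G=2g+\deg\fm$. If $d\geq\max(4G,d_*)$, then every ray class modulo $\fm$ of degree $d$ contains a closed point of degree $d$.
\end{lemma}

\begin{proof}
The number of ray classes of each degree is at most $(1+\sqrt\ell)^{2g}\ell^{\deg\fm}\leq\ell^G$. The $L$-function of a ray class character which is nontrivial in degree zero is a polynomial of degree at most $G$, and its inverse roots have absolute value at most $\sqrt\ell$, by Weil's theorem. Orthogonality of characters shows that $d$ times the number of points sought is at least
$$\ell^{d-G}-O\big(d(G+1)\ell^{d/2}\big),$$
with an absolute implied constant. This is positive for large $d\geq4G$.
\end{proof}

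\subsection{The discriminant}

\begin{proposition}\label{disc}
Fix a hermitian line bundle $\cN$ on $\cZ$ and a constant $C_2$. Suppose that $f\in\Lambda(\cN)$ has $\|f\|\leq C_2\sqrt N$, and has a simple zero at a closed point $y\in Y$ of degree $n\geq N$, with residue field $K$. Then $\pi(y)$ has Weil height at most $C$ with respect to $\cA$, and $|\disc K|\leq C^n$.
\end{proposition}

\begin{proof}
Lemma \ref{short} gives $h(\bar y)\leq CN$, which proves the first assertion. Regard $y$ as an $\cO_K$-point of $\cY$, and consider the hermitian $\cO_K$-module
$$I=y^*\pi^*(\omega_{\cZ/\Z}\otimes\cN).$$
As $\cA$ is ample, the height bound gives $\widehat{\deg}\,I\leq Cn$. The derivative $df(y)$ is a nonzero element of $I\otimes\Q$. We claim that
\begin{equation}\label{claims}
df(y)\in\mathfrak{d}_KI,\qquad \sum_{\tau:K\to\C}\log|df(\tau y)|\leq Cn,
\end{equation}
where $\mathfrak{d}_K$ is the different. Together these give $\log|\disc K|\leq\widehat{\deg}\,I+Cn\leq Cn$, as required.

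The first claim is the classical argument with Noether's different. Let $O$ be the completion of $\cO_K$ at a place above $p$, with fraction field $K'$. Since $\cY$ is regular, the $O$-point $y$ lies in a chart
$$\Spec\Z_p[X_1,\dots,X_e]/(f_1,\dots,f_{e-1})$$
on which $\pi^*\cN$ is trivial. Let $f_e$ represent $f$, and let $y_1,\dots,y_e\in O$ be the coordinates of $y$. Then $df(y)$ is $J=\det(\partial f_i/\partial X_j)(y)$ times a generator of $I\otimes O$. In $O\otimes_{\Z_p}O$ we can write
$$0=f_i(y\otimes1)-f_i(1\otimes y)=\sum_ja_{ij}(y_j\otimes1-1\otimes y_j),$$
where $a_{ij}$ maps to $(\partial f_i/\partial X_j)(y)$ under multiplication. So $\det(a_{ij})$ kills every $y_j\otimes1-1\otimes y_j$. These elements generate the kernel of $K'\otimes K'\to K'$. Thus $\det(a_{ij})$ is $J$ times the diagonal idempotent. It equals $\sum v_i\otimes Jv_i^\vee$, where $(v_i)$ is a basis of $O$ and $(v_i^\vee)$ is the dual basis for the trace. Hence $Jv_i^\vee\in O$ for all $i$, so $J$ lies in the different.

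For the second claim, cover $Z(\C)$ by finitely many discs $\{|t|<1\}$, each inside a chart $\{|t|\leq6\}$ on which the bundles are trivialized. Assign each conjugate $\tau y$ to one sheet over one of these discs. For a given sheet, let $A$ be the supremum of $|f|$ on $\{|t|\leq5\}$. The mean value inequality gives $\sum A^2\leq C\|f\|^2\leq CN$, the sum being over all sheets.

Suppose that $k$ conjugates are assigned to a sheet. Divide $f$ by the corresponding $k$ linear factors and apply the maximum principle. At each of these conjugates we get $|f'|\leq A\,2^{k-1}4^{-k}\leq2^{-k}A$. Their total contribution to $\sum\log|f'|$ is therefore at most
$$k\log A-k^2\log2\leq A^2 .$$
The metrics contribute $O(1)$ for each conjugate. This proves (\ref{claims}).
\end{proof}

\section{Putting the pieces together}\label{sec:final}

\subsection{}
We can now prove the main theorem. We begin with the choices that do not depend on $n$.

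\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: fixed data.} Take $D_0,D_1,\dots$ from Lemma \ref{reference}. We choose $d_0\geq12(2g_Z+\deg H)$, and so large that Lemma \ref{vanishing} and Corollary \ref{poles} apply in all degrees at least $d_0-\deg H$. Note that $\delta\mid d_0$. Only the finitely many $D_t$ with $t\leq d_0+2$ will be used.

For each such $t$, let $\cL_t$ be the extension of $\cO(D_t-H)$ given by Lemma \ref{vanishing}. Choose an integer $b\geq1$ such that $b\cL_t\subset\cO(\bar D_t-\cH)$, with equality away from $b$, for all these $t$. Let $M$ satisfy Lemma \ref{perturb} for all the divisors $D_t+F$. Finally, choose distinct odd primes $\ell_1,\ell_2\notin\Sigma$ which do not divide $bM$, at which $\cZ$ is smooth and $\cH$ has no vertical component.

\emph{Step 2: a divisor of degree $n$.} Let $n$ be a large multiple of $\delta$. Choose $N=2^k$ with
$$(d_0+1)N\leq n<2(d_0+1)N .$$
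Choose $0\leq b_i<e_1$, for $2\leq i\leq m$, with $\sum_{i\geq2}b_ie_i\equiv n-d_0N\pmod{e_1}$. For large $n$ this sum is at most $N$. So we can write
$$n-d_0N-\sum_{i\geq2}b_ie_i=(tN+b_1)e_1,\qquad 0\leq b_1<N,\quad 0\leq t\leq d_0+2 .$$
Let $B$ consist of $b_i$ of the $N$ points above $z_i$, for each $i$. Then $D=\pi^*D_t+B$ has degree $n$.

\emph{Step 3: congruence conditions.} Choose a prime $q$ with $n/2<q<2n/3$. On $\cY_{\F_{\ell_i}}$, let $\fm$ be the restriction of $\pi^*\cH$. It is disjoint from the reduction of $\bar D$. In the notation of Lemma \ref{primes},
$$4G\leq4N(2g_Z+\deg H)\leq n/3 .$$
By that lemma, the ray class of the reduction of $\bar D$ contains a closed point of degree $n$ when $i=1$. When $i=2$, it contains the sum of a point of degree $n-q$ and a point of degree $q$: choose the former first, and then apply the lemma to the complementary class. In each case the divisor found is the zero divisor of a section $1+g_i$, where $g_i$ is a section of $\cO(\bar D-\pi^*\cH)$ on $\cY_{\F_{\ell_i}}$.

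Form $\Lambda_B$ using $\cL_t$. There is a class $s\in\Lambda_B/\ell_1\ell_2\Lambda_B$ such that $bMs$ reduces to $g_i$ modulo $\ell_i$ for both $i$. By Corollary \ref{poles}, it has a representative with $\|s\|\leq C\sqrt N$. Put
$$f=1+bMs .$$

\emph{Step 4: the field.} Modulo $\ell_1$, the zero divisor of $f$ as a section of $\cO(\bar D)$ is a single reduced point of degree $n$. So its zero divisor on $Y$ is a single closed point $y$ of degree $n$. Let $K$ be its residue field.

The Frobenius elements at $\ell_1$ and $\ell_2$ have cycle types $(n)$ and $(q,n-q)$. The Galois group is therefore transitive and contains a $q$-cycle. It is primitive because $q>n/2$, and it contains $A_n$ by Jordan's theorem because $q\leq n-3$. One of the two Frobenius elements is odd, so the group is $S_n$. In particular, the only proper subfield of $K$ is $\Q$.

The point $\pi(y)$ is not rational, since $n>N$. So it has residue field $K$. By Lemma \ref{perturb} it is a solution on $Z$, and $x=j(\pi(y))$ is a solution of the original problem. The map $\varphi\circ j:Z\to\mathbb{P}^1$ has fixed degree. So for large $n$ the function $\varphi$ is defined at $x$ and $\varphi(x)\notin\Q$. Hence $\Q(\varphi(x))=\Q(x)=K$.

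\emph{Step 5: the discriminant and the height.} Regard $f$ as an element of $\Lambda(\cN)$, where $\cN=\cO(\bar D_t+\bar F)$ is one of finitely many fixed bundles. Then $\|f\|\leq C\sqrt N$. As a section of $\pi^*\cN$ it still has a simple zero at $y$, because for large $n$ the point $y$ does not lie over $F$. Proposition \ref{disc} gives $|\disc K|\leq C^n$. It also bounds the height of $\pi(y)$, and hence that of $\varphi(x)$.
\end{proof}

\section{Three applications}\label{sec:apps}

\subsection{}
Call a number field an \emph{$S_n$-field} if it has degree $n$ and its normal closure has Galois group $S_n$. In each of the following problems $\Sigma$ is empty and the index is $1$.

\begin{corollary}
Let $V/\Q$ be a smooth projective geometrically connected variety of positive dimension with a zero-cycle of degree one. There is a constant $C$ such that, for all large $n$, some closed point of $V$ has as residue field an $S_n$-field $K$ with $|\disc K|\leq C^n$. If $V$ is an elliptic curve, then $\rk V(K)>\rk V(\Q)$.
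\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to a projective model of $V$. Suppose that $V$ is an elliptic curve and that $ax\in V(\Q)$ for the point $x$ obtained and some $a\geq1$. Then $S_n$ is a subquotient of $(\Z/a\Z)^2\rtimes\mathrm{GL}_2(\Z/a\Z)$, which is impossible for large $n$.
\end{proof}

\begin{corollary}
There is an absolute constant $C$ such that, for all large $n$, some $S_n$-field $K$ with $|\disc K|\leq C^n$ is generated by a unit $u$ for which $1-u$ is also a unit.
\end{corollary}

\begin{proof}
Take $\cV=\Spec\Z[u,1/u(1-u)]$ and $\varphi=u$. The roots of $u^2-u+1$ and $u^3-u-1$ are solutions of degrees $2$ and $3$.
\end{proof}

\begin{corollary}
There is an absolute constant $C$ such that, for all large $n$, some $S_n$-field $K$ with $|\disc K|\leq C^n$ carries an elliptic curve with everywhere good reduction whose $j$-invariant generates $K$.
\end{corollary}

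\begin{proof}
The curve $y^2+a_1xy+a_3y=x^3$ has discriminant $\Delta=a_3^3(a_1^3-27a_3)$. Take $\cV=\Spec\Z[a_1,a_3,1/\Delta]$, and let $\varphi$ be the $j$-invariant. The point $(\sqrt[3]{28},1)$ has $\Delta=1$, and is a solution of degree $3$. Tate's example $(1,\varepsilon^2)$, with $\varepsilon=(5+\sqrt{29})/2$, has $\Delta=-\varepsilon^{10}$, and is a solution of degree $2$.
\end{proof}

\end{document}
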